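\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The critical Schr\"odinger equation in dimension three]{Sign-changing
solutions and a sharp solvability criterion for the critical Schr\"odinger
equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

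\begin{abstract}
We consider the equation
\[
-\Delta u+Vu=u^5
\]
in $\R^3$, or in a ball with Dirichlet boundary conditions. For radial
potentials, we prove that the Pohozaev identity is the only obstruction to
solvability: a nontrivial solution exists if and only if $|x|^2V(|x|)$ is not
nondecreasing, and in that case there are infinitely many nonradial
sign-changing solutions. For axially symmetric potentials, we obtain the
three-dimensional case of the multiplicity theorems of Chen--Wei--Yan and
Peng--Wang--Yan, with sign-changing solutions in place of positive ones. The
solutions consist of a large number of copies of a nodal entire solution,
inverted near its zero set and placed along a circle. Their interaction is
determined by a variational problem in a slab.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be an open subset of $\R^3$ and let $V\in C(\overline\Omega)$.
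This paper is concerned with the critical Schr\"odinger equation
\begin{equation}\label{eq:P}
-\Delta u+Vu=u^5\quad\text{in }\Omega,\qquad
u\in D^{1,2}_0(\Omega),\qquad \int_\Omega|V|u^2<\infty,
\end{equation}
whose energy is
\[
J(u)=\frac12\int_\Omega(|\nabla u|^2+Vu^2)-\frac16\int_\Omega u^6 .
\]
Our main purpose is to decide exactly which radial potentials admit a
nontrivial solution when $\Omega$ is a ball or the whole space.

A necessary condition comes from the identity of Pohozaev~\cite{Po}. Apart
from the case $\Omega=\R^3$, $V\equiv0$, the function
$V+\frac12x\cdot\nabla V$ must be negative somewhere. For a radial potential,
this means that $|x|^2V(|x|)$ must fail to be nondecreasing.

In higher dimensions, much is known in the converse direction. For $N\ge4$,
Brezis and Nirenberg~\cite{BN} found a positive solution in a bounded domain
whenever $-\Delta+V$ is coercive and $V$ is negative somewhere. When $V\ge0$,
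the Sobolev quotient has no minimizer unless $V\equiv0$. Benci and
Cerami~\cite{BC} obtained a positive solution in $\R^N$ for potentials that
are small in $L^{N/2}$, and Passaseo~\cite{Pa} treated suitably concentrated
potentials in bounded domains.

Smallness can be replaced by symmetry. Following the idea of Wei and
Yan~\cite{WY} of letting the number of bubbles tend to infinity, Chen, Wei,
and Yan~\cite{CWY} constructed infinitely many positive solutions in $\R^N$,
$N\ge5$. They assumed that $V\ge0$ is bounded and radial and that $|x|^2V$ has
a positive local extremum. V\'etois and Wang~\cite{VW} extended this
construction to $N=4$. For $N\ge5$, Peng, Wang, and Yan~\cite{PWY} allowed
potentials $V(|x'|,x'')$ with $x'\in\R^2$, and replaced the extremum by a
critical point of $|x'|^2V$ with nonzero degree.

These constructions do not extend to dimension three, where positive solutions
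are much more rigid. On closed three-manifolds they have bounded energy, by
the work of Li and Zhu~\cite{LZ}. Moreover, Druet and Laurain~\cite{DL} proved
that, in a star-shaped three-dimensional domain, the nonexistence of positive
solutions given by the Pohozaev identity survives small $C^{0,\eta}$
perturbations of $V$. The converse to Pohozaev's theorem is therefore false
for positive solutions. To our knowledge, it has remained open for solutions
of arbitrary sign, as have the three-dimensional cases of~\cite{CWY,PWY}.

For $V=-\lambda<0$ in a ball, this converse is the first problem in the list
of Brezis~\cite{Br}. It was solved by Sun, Wei, and Yang~\cite{SWY}; see
also~\cite{SWY2}. Their building block is the nodal entire solution of del
Pino, Musso, Pacard, and Pistoia~\cite{DMPP}, whose nondegeneracy is due to
Musso and Wei~\cite{MW}. They invert it near a point of its zero set, so that
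it decays like $|x|^{-2}$ rather than $|x|^{-1}$. Such an inversion also
appears in the work of Yuan~\cite{Yu} on the wave equation. Recently,
Wu~\cite{Wu} used the same block, with even instead of odd reflections, to
solve the Neumann problem in the ball for every constant potential $\mu>0$.
In~\cite{SWY,Wu} the potential is constant, and the bubbles are kept in place
by the boundary. We take the building block and the two kinds of reflection
from these papers, and show that the potential itself can keep the bubbles in
place.

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $\Omega=\{x\in\R^3:|x|<R\}$ with $0<R\le\infty$, and let
$V=V(|x|)\in C^1(\overline\Omega)$. If $R=\infty$, assume that $V\not\equiv0$
and $\liminf_{|x|\to\infty}|x|^2V\ge0$. The following statements are
equivalent.
\begin{enumerate}
\item Problem~\eqref{eq:P} has a nontrivial solution.
\item Problem~\eqref{eq:P} has a sequence of nonradial sign-changing solutions
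whose energies tend to $+\infty$.
\item The function $\varrho\mapsto\varrho^2V(\varrho)$ is not nondecreasing on
$(0,R)$.
\end{enumerate}
\end{theorem}

No bound on the size or the growth of $V$ is required. For example, (ii) holds
for every nonzero radial $C^1$ potential $V\ge0$ in $L^{3/2}(\R^3)$. The
equation $-\Delta u+|x|^2u=\lambda u+u^5$ has a nontrivial solution in $\R^3$
exactly when $\lambda>0$. In the unit ball, (ii) holds for
$V=\mu(1-|x|^2)$ and all $\mu>0$, although by~\cite{DL} there is no positive
solution for small $\mu$. The case $V=-\lambda$ is the theorem of~\cite{SWY}.

The existence part only needs an axis of symmetry. Write
$x=(z,x_3)\in\mathbb C\times\R$, and suppose that $\Omega$ and $V$ are
invariant under rotations about the $x_3$-axis. Set
\[
\Omega^+=\{b=(\rho,0,b_3)\in\Omega:\rho>0\},\qquad W(b)=\rho^2V(b).
\]
We regard $\Omega^+$ as an open subset of the plane $\Pi=\{x_2=0\}$.

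\begin{theorem}\label{thm:axial}
Let $\sigma\in\{1,-1\}$ and $w=\sigma W$. Assume that $V\ge0$ if $\sigma=1$,
and that $W$ is bounded below if $\sigma=-1$. Suppose that one of the
following conditions holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a compact set $D\subset\Omega^+$ with $w>0$ on $D$ and
$\max_Dw>\max_{\partial D}w$.
\item The function $w$ is $C^2$ near a point $b_0\in\Omega^+$ with
$w(b_0)>0$, and $b_0$ is an isolated zero of $\nabla w$ with nonzero local
degree.
\item $\Omega$ is a ball centered at the origin, $\sigma=-1$, and $V$ is
negative somewhere.
\end{enumerate}
Then, for every sufficiently large even $K$, problem~\eqref{eq:P} has a
sign-changing solution $u_K$ which is not axially symmetric and satisfies
\begin{equation}\label{eq:sym}
u_K(\bar z,x_3)=u_K(z,x_3),\qquad
u_K(e^{2\pi i/K}z,x_3)=\sigma u_K(z,x_3).
\end{equation}
Moreover, $J(u_K)=KC_q+O(K^{-5})$, where $C_q>0$ is independent of $\Omega$
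and $V$.
\end{theorem}

With $\sigma=1$, conditions (a) and (b) give the three-dimensional versions
of~\cite{CWY,PWY}. For potentials that decay, nothing needs to be checked.

\begin{corollary}\label{cor}
Let $V\in C(\R^3)$ be axially symmetric, with $V\not\equiv0$ and
$|z|^2V(x)\to0$ as $|x|\to\infty$. Then \eqref{eq:P} has sign-changing
solutions of arbitrarily large energy in $\R^3$.
\end{corollary}

Our argument uses the axial symmetry in an essential way, and we make no claim
about potentials without it.

Section~\ref{sec:outline} introduces the profile, the parameters, and the
reduced energy. The reduction is carried out in Section~\ref{sec:red}, and the
results above are proved in Section~\ref{sec:proof}. The three appendices deal
with the approximate solution, the expansion of the energy, and the limit
problem in a slab.

\section{Outline of the proof}\label{sec:outline}

We place one bubble in a sector of angle $2\pi/K$ and reflect it across the
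flat faces. If the reflections are even, the copies attract each other, and
this balances a positive potential. If they are odd, the copies repel each
other, and this balances a negative potential. Unlike~\cite{SWY,Wu}, we do not
sum the interactions explicitly. Only their sign and their scaling are needed,
and both follow from a comparison of Dirichlet integrals.

The following known facts are all that we use about the profile.

\begin{lemma}[Properties of the profile]\label{lem:q}
The equation $\Delta q+q^5=0$ has a smooth sign-changing solution
$q\in D^{1,2}(\R^3)$, even in $y_2$, with the following properties.
\begin{enumerate}
\item $q(y)=|y|^{-1}q(y/|y|^2)$ for $y\ne0$.
\item The plane $\Pi$ contains a smooth closed embedded curve $\Gamma$ on
which $q=0$ and $\nabla q\neq0$.
\item The space $\mathcal Z$ of solutions $g\in D^{1,2}(\R^3)$ of
$\Delta g+5q^4g=0$ that are even in $y_2$ is spanned by
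\[
q^0:=\tfrac12q+y\cdot\nabla q,\quad y_1\partial_3q-y_3\partial_1q,\quad
\partial_iq,\quad |y|^2\partial_iq-2y_iq^0\qquad(i=1,3).
\]
\end{enumerate}
\end{lemma}

The solution and (i) are from~\cite{DMPP}, (ii) is from
\cite[Theorem~2.1]{SWY}, and (iii) is from~\cite{MW}. These facts are
collected in \cite[Lemma~2.1]{Wu}, with the roles of $y_2$ and $y_3$
interchanged. We fix $q$ and a basis $g_1,\dots,g_n$ of $\mathcal Z$, and put
$C_q=\frac13\int q^6$.

For $\xi\in\Pi$ and a function $g$, write
\[
g_\xi(Y)=|Y|^{-1}g\bigl(\xi+Y/|Y|^2\bigr).
\]
Then $q_\xi$ is again a solution, and the functions $(g_l)_\xi$ form a basis
of its even kernel. By (i), all these functions are smooth in $(\xi,Y)$. Their
derivatives of order $k$ in $Y$ are $O(\langle Y\rangle^{-1-k})$, locally
uniformly in $\xi$, where $\langle Y\rangle=(1+|Y|^2)^{1/2}$. The same is true
after differentiation in $\xi$. For $\zeta\in\Gamma$ we have
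$q_\zeta=O(\langle Y\rangle^{-2})$, so that
\[
C_*(\zeta):=\int_{\R^3}q_\zeta^2
\]
is a positive continuous function on $\Gamma$.

\medskip\noindent\emph{The symmetry class.}
Let $\cH$ be the completion of $C_c^\infty(\Omega)$ with respect to
$\int(|\nabla u|^2+V_+u^2)$. For even $K$, let $\cH_K$ be the subspace of
functions satisfying \eqref{eq:sym}. We identify these functions with their
restrictions to the sector $\Sigma=\{x\in\Omega:|\arg z|<\pi/K\}$, and set
\[
\|u\|^2=\int_\Sigma(|\nabla u|^2+Vu^2),\qquad J_\Sigma=J/K .
\]
If $\sigma=-1$, the angular frequencies of $u\in\cH_K$ are at least $K/2$.
Hence
\begin{equation}\label{eq:ang}
\int_\Sigma\frac{u^2}{|z|^2}\le\frac4{K^2}\int_\Sigma|\nabla u|^2
\qquad(\sigma=-1).
\end{equation}
For both signs it follows that
\begin{equation}\label{eq:coer}
\|u\|^2\ge(1-CK^{-2})\int_\Sigma(|\nabla u|^2+V_+u^2).
\end{equation}
Thus $\|\cdot\|$ is a Hilbert norm on $\cH_K$ for large $K$, and we denote the
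dual norm by $\|\cdot\|_*$. Averaging test functions over the symmetry group
shows that critical points of $J_\Sigma$ in $\cH_K$ solve \eqref{eq:P}.

\medskip\noindent\emph{The parameters.}
The center $b=(\rho,0,b_3)$ of the bubble varies in a compact set $D$ on which
$w>0$. In case (a), $D$ is given. In case (b), it is a small neighborhood of
$b_0$. In case (c), we fix $0<w_*<\sup w$ and take
$D=\{b\in\overline{\Omega^+}:w(b)\ge w_*\}$. In every case $\rho$ is bounded
away from zero on $D$. Put
\[
h=\rho/K,\qquad D_K=\{b\in D:\dist(b,\partial\Omega)\ge2h\}.
\]
Unless we say otherwise, we use the rescaled variable $X=(x-b)/h$ and replace
$u(x)$ by $h^{1/2}u(b+hX)$. This preserves $\|\cdot\|$, $J_\Sigma$, and the
$L^6$ norm. The sector becomes a set $\Sigma_b$ containing the unit ball
$B_1$, and the potential becomes
\begin{equation}\label{eq:VK}
V_K(X)=h^2V(b+hX)=K^{-2}\bigl(W(b)+o(1)\bigr)\quad\text{for bounded }X .
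\end{equation}

The shape of the bubble is described by
\[
A=(t,s,\zeta,\beta)\in\cA:=[t_0,t_0^{-1}]\times[-1,1]\times\Gamma\times S^1,
\]
where $t_0>0$ will be fixed in Section~\ref{sec:proof}. Let $R_\beta$ be the
rotation by $\beta$ about the $X_2$-axis, and set
\[
\eps=tK^{-2},\qquad
\xi=\zeta+sK^{-2}\frac{\nabla q(\zeta)}{|\nabla q(\zeta)|},
\]
\[
Q(X)=\eps^{-1/2}q_\xi(R_\beta X/\eps),\qquad
Z_l(X)=\eps^{-1/2}(g_l)_\xi(R_\beta X/\eps).
\]
Fix a radial function $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and
$\chi=1$ on $B_{1/2}$. The approximate solution and the approximate cokernel
are
\[
U=\chi Q,\qquad Y_l=\chi Q^4Z_l .
\]
At distance of order one from the center, $K^3Q$ is close to the harmonic
function
\begin{equation}\label{eq:Pdef}
P(X)=\frac a{|X|}+\frac{p\cdot X}{|X|^3},\qquad
a=t^{1/2}s|\nabla q(\zeta)|,\quad p=t^{3/2}R_\beta^T\nabla q(\zeta)\in\Pi .
\end{equation}
From now on, $C$ and all error terms are uniform in $(b,A)\in D_K\times\cA$,
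and $C$ does not depend on $K$.

\medskip\noindent\emph{The reduced energy.}
For each $(b,A)$, we find a small function $\phi$ such that $U+\phi$ solves
the equation up to a combination of the $Y_l$. We then define
\[
\Phi_K(b,A)=J_\Sigma(U+\phi),\qquad \Psi_K=2\sigma K^6(\Phi_K-C_q).
\]
The asymptotic behavior of $\Psi_K$ is governed by
\begin{equation}\label{eq:model}
\cM(w,A)=wt^2C_*(\zeta)-\kappa|p|^2-\kappa_0a^2,
\end{equation}
evaluated at $w=w(b)$. The constants $\kappa\in(0,\infty)$ and
$\kappa_0\in(0,\infty]$ depend only on $\sigma$. We have $\kappa_0=\infty$
when $\sigma=1$, with the convention $\infty\cdot0=0$. The maximum of $\cM$
in $A$ is a constant multiple of $w^3$, and this is why the center is located
by $w$.

\section{Finite-dimensional reduction}\label{sec:correction}\label{sec:red}

We begin with the embedding inequalities in the thin sector. Sobolev's
inequality in $\Omega$ and \eqref{eq:coer} give
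$K\int_{\Sigma_b}\varphi^6\le C(K\|\varphi\|^2)^3$ for $\varphi\in\cH_K$. Let
$\bar\varphi$ be the mean of $\varphi$ on $B_1$. Using also the
Sobolev--Poincar\'e inequality in $B_1$, we obtain
\begin{equation}\label{eq:sob}
\|\varphi\|_{L^6(\Sigma_b)}+|\bar\varphi|\le CK^{1/3}\|\varphi\|,\qquad
\|\varphi-\bar\varphi\|_{L^6(B_1)}\le C\|\varphi\| .
\end{equation}
By duality,
\begin{equation}\label{eq:dual}
\|g\|_*\le CK^{1/3}\|g\|_{L^{6/5}},\qquad
\|g\|_*\le C\bigl(\|g\|_{L^{6/5}}+K^{1/3}\|g\|_{L^1}\bigr)
\ \text{ if }\supp g\subset B_1 .
\end{equation}
Together with Lemma~\ref{lem:A1}, these inequalities imply
\begin{equation}\label{eq:form}
\|Y_l\|_*\le C,\qquad \int U^4\varphi^2\le C\|\varphi\|^2 .
\end{equation}

\subsection{The Linear Problem}
Write $L=-\Delta+V_K-5U^4$.

\begin{lemma}\label{lem:lin}
For large $K$, every $g\in\cH_K^*$, and every $m\in\R^n$, the problem
\[
L\varphi=g+\sum_lc_lY_l,\qquad \int Y_l\varphi=m_l\quad(1\le l\le n)
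\]
has a unique solution $(\varphi,c)\in\cH_K\times\R^n$. It satisfies
$\|\varphi\|+|c|\le C(\|g\|_*+|m|)$.
\end{lemma}

\begin{proof}
For fixed $K$ the problem is Fredholm of index zero, so it is enough to prove
the estimate. If the estimate fails, there is a sequence $K\to\infty$ with
$\|\varphi\|+|c|=1$ and $\|g\|_*+|m|\to0$. We may assume that the parameters
converge and that $c\to c^\infty$. In particular, $\xi\to\zeta\in\Gamma$.

Consider
\[
\widetilde\varphi(Y)=\eps^{1/2}(\varphi-\bar\varphi)(\eps R_\beta^{-1}Y),
\qquad |Y|<1/\eps .
\]
By \eqref{eq:sob}, these functions are bounded in $L^6$ and their gradients
are bounded in $L^2$. Also $\eps^{1/2}\bar\varphi=O(K^{-2/3})$. Along a
subsequence, $\widetilde\varphi$ converges weakly to a function
$\varphi_\infty\in D^{1,2}(\R^3)$ which is even in $Y_2$ and satisfies
\[
-\Delta\varphi_\infty-5q_\zeta^4\varphi_\infty
=q_\zeta^4\sum_lc_l^\infty(g_l)_\zeta,\qquad
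\int q_\zeta^4(g_l)_\zeta\,\varphi_\infty=0 .
\]
In the last relation we used $|\bar\varphi|\,\|Y_l\|_{L^1}\le CK^{-2/3}$.
Testing the equation with $\sum_lc_l^\infty(g_l)_\zeta$ gives $c^\infty=0$.
Lemma~\ref{lem:q}(iii) then gives $\varphi_\infty=0$.

After rescaling, $U^4$ converges in $L^{3/2}$, while $\widetilde\varphi^2$
tends weakly to zero in $L^3$. Moreover,
$\bar\varphi^2\int U^4\le CK^{-4/3}$. Hence $\int U^4\varphi^2\to0$. Testing
the equation with $\varphi$, we find $\|\varphi\|\to0$, which is a
contradiction.
\end{proof}

\subsection{The Nonlinear Problem}
Set
\[
E=\Delta U-V_KU+U^5,\qquad N(\phi)=(U+\phi)^5-U^5-5U^4\phi .
\]
Let $f_P=2\nabla\chi\cdot\nabla P+P\Delta\chi$, a smooth function supported in
$B_1\setminus B_{1/2}$. The main part of the correction is the solution
$v\in\cH_K$ of
\begin{equation}\label{eq:v}
(-\Delta+V_K)v=K^{-3}f_P\quad\text{in }\cH_K^* .
\end{equation}

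\begin{proposition}\label{prop:red}
For large $K$, there is a pair $(\phi,c)\in\cH_K\times\R^n$, depending
smoothly on $(b,A)$, such that $u=U+\phi$ satisfies
\begin{equation}\label{eq:proj}
-\Delta u+V_Ku-u^5=\sum_lc_lY_l,\qquad \int Y_l\phi=0\quad(1\le l\le n).
\end{equation}
Moreover,
\begin{equation}\label{eq:phi}
\|\phi\|\le CK^{-8/3},\qquad \|\phi-v\|\le CK^{-10/3}.
\end{equation}
\end{proposition}

\begin{proof}
The equation in \eqref{eq:proj} reads $L\phi=E+N(\phi)+\sum c_lY_l$. By
Lemma~\ref{lem:A1} and \eqref{eq:dual}, $\|E\|_*\le CK^{-8/3}$. For
$\|\phi_1\|,\|\phi_2\|\le K^{-1}$, H\"older's inequality, \eqref{eq:sob}, and
\eqref{eq:dual} give
\[
\|N(\phi_1)-N(\phi_2)\|_*\le CK(\|\phi_1\|+\|\phi_2\|)\|\phi_1-\phi_2\| .
\]
Lemma~\ref{lem:lin} and the contraction principle now produce a unique
solution in a ball of radius $CK^{-8/3}$. In the original variables, the space
and the functional do not depend on $(b,A)$, and $U$ and $Y_l$ depend smoothly
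on $(b,A)$. The implicit function theorem therefore gives smooth dependence.

The difference $\psi=\phi-v$ solves
\[
L\psi=(E-K^{-3}f_P)+5U^4v+N(\phi)+\sum_lc_lY_l,\qquad
\int Y_l\psi=-\int Y_lv .
\]
We have $\|N(\phi)\|_*\le CK^{-13/3}$. By Lemmas~\ref{lem:A1}
and~\ref{lem:A2}, the other data are $O(K^{-10/3})$. A second application of
Lemma~\ref{lem:lin} completes the proof.
\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

It remains to choose $(b,A)$ so that $c=0$. Let $\delta$ denote
differentiation along a variation of the parameters, performed in the original
variables. Differentiating the constraints in \eqref{eq:proj}, we obtain
\begin{equation}\label{eq:dPhi}
\delta\Phi_K=\sum_lc_l\int Y_l(\delta U+\delta\phi)
=\sum_lc_l\int\bigl(Y_l\,\delta U-\phi\,\delta Y_l\bigr).
\end{equation}

\begin{lemma}\label{lem:crit}
For large $K$, if $(b,A)$ is an interior critical point of $\Phi_K$, then
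$c=0$.
\end{lemma}

\begin{proof}
The map $(b,A)\mapsto(b,h\eps,\xi,\beta)$ is a local diffeomorphism. The six
parameters on the right describe an open set of the M\"obius maps that commute
with the reflection in $\Pi$. By Lemma~\ref{lem:q}(iii), there is therefore a
variation with $\delta Q=\sum_lc_lZ_l$. By compactness, we can choose it so
that
\[
\frac{|\delta b|+|\delta(h\eps)|}{h\eps}+|\delta\xi|+|\delta\beta|\le C|c| .
\]
In the rescaled variables we then have
\[
|\delta\chi|\le CK^{-2}|c|,\qquad
|\delta Y_l|\le C|c|K^5\langle K^2X\rangle^{-8},
\]
and $\|\delta Y_l\|_*\le C|c|$ by \eqref{eq:dual}. Thus \eqref{eq:dPhi}
becomes
\[
0=\int\chi^2Q^4\Bigl(\sum_lc_lZ_l\Bigr)^2+O\bigl((K^{-2}+\|\phi\|)|c|^2\bigr).
\]
The integral is at least $|c|^2/C$, so $c=0$.
\end{proof}

The next statement follows by combining Proposition~\ref{prop:B1} with
Lemmas~\ref{lem:C1} and~\ref{lem:C2}.

\begin{proposition}\label{prop:lim}
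Let $(b_K,A_K)\in D_K\times\cA$ converge to $(b,A)$ along a sequence
$K\to\infty$, and put $d_K=K\dist(b_K,\partial\Omega)$.
\begin{enumerate}
\item We have $\limsup\Psi_K(b_K,A_K)\le\cM(w(b),A)$. The inequality is strict
if $d_K$ is bounded, which can happen only in case \textup{(c)}.
\item If $s_K=0$ and $d_K\to\infty$, then
$\Psi_K(b_K,A_K)\to\cM(w(b),A)$.
\end{enumerate}
\end{proposition}

We now fix $t_0$. By \eqref{eq:Pdef}, $|p|^2=t^3|\nabla q(\zeta)|^2$. For
given $w>0$, $\zeta$, and $\beta$, the function \eqref{eq:model} is therefore
maximized only at
\[
s=0,\qquad t=\frac{2wC_*(\zeta)}{3\kappa|\nabla q(\zeta)|^2}.
\]
Choose $t_0$ so that all these values of $t$, for $w\in w(D)$ and
$\zeta\in\Gamma$, lie in $(t_0,t_0^{-1})$. The function $\cM$ is upper
semicontinuous, and hence, for $w\in w(D)$,
\begin{equation}\label{eq:gap}
\max_{\partial\cA}\cM(w,\cdot)<\max_{\cA}\cM(w,\cdot)=Mw^3,\qquad
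M=\max_\Gamma\frac{4C_*^3}{27\kappa^2|\nabla q|^4}.
\end{equation}

\begin{theorem}\label{thm:max}
In cases \textup{(a)} and \textup{(c)}, the maximum of $\Psi_K$ over
$D_K\times\cA$ is attained in the interior for large $K$. It converges to
$M(\max_Dw)^3$.
\end{theorem}

\begin{proof}
Put $w_1=\max_Dw$. There are points $b\in D\cap\Omega$ with $w(b)$ arbitrarily
close to $w_1$. Applying Proposition~\ref{prop:lim}(ii) to such a point and to
a maximizer of $\cM(w(b),\cdot)$, we obtain
\[
\liminf_{K\to\infty}\max\Psi_K\ge Mw_1^3 .
\]
Let $(b_K,A_K)$ be maximizers, and let $(b,A)$ be the limit of any convergent
subsequence. Proposition~\ref{prop:lim}(i) and \eqref{eq:gap} show that
\[
w(b)=w_1,\qquad A\notin\partial\cA,\qquad d_K\to\infty,
\]
and that the maximum tends to $Mw_1^3$. In case (a), the first relation gives
$b\notin\partial D$. In case (c), we have $w(b_K)>w_*$ and
$\dist(b_K,\partial\Omega)>2h$ for large $K$. In both cases $(b_K,A_K)$ is
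eventually an interior point.
\end{proof}

For case (b), we recall two standard facts about the flow of $\nabla w$;
see~\cite{Co,Ry,Mc}. First, the isolated rest point $b_0$ has arbitrarily
small compact neighborhoods $D$ which are isolating blocks. This means that
every point of $\partial D$ is a strict ingress, strict egress, or bounce-off
point, and that the set $D^{\rm ex}$ of points of the last two types is
closed. Second, the Euler characteristic of the Conley index
$D/D^{\rm ex}$ equals, up to sign, the local degree of $\nabla w$ at $b_0$.
Under (b), therefore, $D^{\rm ex}$ is not a strong deformation retract of $D$.

\begin{theorem}\label{thm:saddle}
In case \textup{(b)}, there is a block $D$ such that, for large $K$, the
function $\Psi_K$ has an interior critical point in $D\times\cA$. The
corresponding critical values are bounded.
\end{theorem}

\begin{proof}
Let $A_0$ maximize $\cM(w(b_0),\cdot)$. By \eqref{eq:gap}, we can choose
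$\ell>0$ with
\[
\max_{\partial\cA}\cM(w(b_0),\cdot)<\ell<\cM(w(b_0),A_0).
\]
Take a block $D$ on which $\nabla w$ vanishes only at $b_0$, and so small that
these inequalities hold with $b_0$ replaced by any $b\in D$. By
Proposition~\ref{prop:lim}, for large $K$ the compact set
\[
\mathcal S=\{(b,A)\in D\times\cA:\Psi_K(b,A)\ge\ell\}
\]
contains $D\times\{A_0\}$ and does not meet $D\times\partial\cA$. The same
proposition shows that $\Psi_K\le C$.

Let $\vartheta(b)\in[0,1]$ be a smooth function which equals $1$ near
$\partial D$ and $0$ near $b_0$. By Proposition~\ref{prop:B2},
\begin{equation}\label{eq:trans}
\nabla w\cdot\nabla_b\Psi_K>0\quad\text{at all points of $\mathcal S$ with }
b\in\supp\vartheta .
\end{equation}
In particular, any critical point in $\mathcal S$ is interior. Suppose that
there is none, and consider the vector field
\[
\mathcal Y=\vartheta(b)\,(\nabla w(b),0)+(1-\vartheta(b))\,\nabla\Psi_K .
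\]
By \eqref{eq:trans} and compactness, $\mathcal Y\cdot\nabla\Psi_K$ has a
positive lower bound on $\mathcal S$.

Let $(b(\tau),A(\tau))$ be the orbit of $\mathcal Y$ starting at $(b,A_0)$. It
remains in $\mathcal S$ as long as $b(\tau)\in D$, and $\Psi_K$ increases
along it at a definite rate. Hence $b(\tau)$ leaves $D$ at a finite time
$\tau(b)$. Near $\partial D$, the component $b(\tau)$ follows the flow of
$\nabla w$. Thus it leaves through $D^{\rm ex}$, and $\tau(b)=0$ for
$b\in D^{\rm ex}$. Since $D$ is a block, $\tau(b)$ is continuous, as in
Wa\.zewski's theorem~\cite{Co}. The map
\[
(b,\lambda)\longmapsto b(\lambda\tau(b)),\qquad 0\le\lambda\le1,
\]
is then a strong deformation retraction of $D$ onto $D^{\rm ex}$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:axial}]
Theorems~\ref{thm:max} and~\ref{thm:saddle} give an interior critical point at
which $\Psi_K=O(1)$. By Lemma~\ref{lem:crit}, $u_K=U+\phi$ solves
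\eqref{eq:P} and satisfies \eqref{eq:sym}. Its energy is
$K\Phi_K=KC_q+O(K^{-5})$.

By \eqref{eq:sob} and \eqref{eq:phi}, $\|u_K-U\|_{L^6(\Sigma_b)}\to0$. The
positive and negative parts of $U$ have $L^6$ norms bounded away from zero, so
$u_K$ changes sign. Finally, the measure $u_K^6\,dX$ on $\Sigma_b$
concentrates at the single point $X=0$. Hence $u_K$ is not axially symmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The function $W$ is bounded and tends to zero on the axis and at infinity.
Take $\sigma=-1$ if $V$ is negative somewhere, and $\sigma=1$ otherwise. Then
condition (a) holds with $D=\{w\ge\frac12\max w\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (ii) implies (i). Write $W_0(\varrho)=\varrho^2V(\varrho)$, so that
$W(b)=\rho^2|b|^{-2}W_0(|b|)$.

Assume (iii). Suppose first that $V$ is negative somewhere, and take
$\sigma=-1$. The hypotheses imply that $W$ is bounded below. If $R<\infty$,
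condition (c) holds. If $R=\infty$, then $\limsup_{|b|\to\infty}w\le0$, and
(a) holds with $D=\{w\ge\frac12\max w\}$.

Suppose next that $V\ge0$, and take $\sigma=1$. There are
$\varrho_1<\varrho_2<R$ and $w_*>0$ with
$W_0(\varrho_2)<w_*<W_0(\varrho_1)$. The set
\[
D=\{b\in\Omega^+:|b|\le\varrho_2,\ w(b)\ge w_*\}
\]
is compact, and $w=w_*<\max_Dw$ on its boundary. So (a) holds. In all cases,
Theorem~\ref{thm:axial} gives (ii).

It remains to show that (i) implies (iii). Suppose that $W_0$ is
nondecreasing. Then
\[
V\ge0,\qquad V+\tfrac12x\cdot\nabla V=\frac{W_0'(|x|)}{2|x|}\ge0 .
\]
A solution $u$ belongs to $C^2(\overline\Omega)$ by elliptic regularity. We
multiply the equation by $x\cdot\nabla u+\frac12u$ and integrate. If
$R<\infty$, the result is
\[
\int_\Omega\bigl(V+\tfrac12x\cdot\nabla V\bigr)u^2
+\frac R2\int_{\partial\Omega}(\partial_\nu u)^2=0 .
\]
Thus $\partial_\nu u=0$, and $u\equiv0$ by unique continuation. If
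$R=\infty$, integration over $B_\varrho$ gives
\[
\int_{B_\varrho}\bigl(V+\tfrac12x\cdot\nabla V\bigr)u^2
\le C\varrho\int_{\partial B_\varrho}
\bigl(|\nabla u|^2+Vu^2+u^6+|x|^{-2}u^2\bigr).
\]
By Hardy's inequality, the integrand on the right belongs to $L^1(\R^3)$. The
right-hand side therefore tends to zero along some sequence
$\varrho\to\infty$. It follows that $u=0$ on the open set where
$W_0'(|x|)>0$. This set is nonempty because $V\not\equiv0$, and unique
continuation again gives $u\equiv0$.
\end{proof}

\appendix

\section{Estimate of Approximate Solution}

\begin{lemma}\label{lem:A1}
In $B_1$ we have
\begin{equation}\label{eq:point}
|Q|\le CK\langle K^2X\rangle^{-2},\qquad
|Z_l|\le CK\langle K^2X\rangle^{-1}.
\end{equation}
Consequently,
\[
\|U\|_{L^6}+\|Y_l\|_{L^{6/5}}\le C,\qquad
\|U^4\|_{L^{6/5}}+\|Y_l\|_{L^1}\le CK^{-1},\qquad
\|U^4\|_{L^1}\le CK^{-2}.
\]
Moreover, $|Q|\le CK^{-3}|X|^{-1}$ for $|X|\ge\frac12$, and
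\begin{equation}\label{eq:far}
\|Q-K^{-3}P\|_{C^1(B_1\setminus B_{1/2})}+\|E-K^{-3}f_P\|_{L^{6/5}}
\le CK^{-5}.
\end{equation}
\end{lemma}

\begin{proof}
For $|X|\ge\eps$, Taylor's formula gives
\[
Q(X)=\frac{\eps^{1/2}q(\xi)}{|X|}
+\eps^{3/2}\frac{R_\beta^T\nabla q(\xi)\cdot X}{|X|^3}
+O\Bigl(\frac{\eps^{5/2}}{|X|^3}\Bigr),
\]
and this expansion can be differentiated. By the choice of $\xi$,
\[
q(\xi)=sK^{-2}|\nabla q(\zeta)|+O(K^{-4}),\qquad
\nabla q(\xi)=\nabla q(\zeta)+O(K^{-2}).
\]
Since $|Q|\le CK$ everywhere, the pointwise bounds for $Q$ and the first
estimate in \eqref{eq:far} follow. The bound for $Z_l$ is the decay of
$(g_l)_\xi$. The integral bounds are obtained from \eqref{eq:point} by
scaling.

Finally,
\[
E=2\nabla\chi\cdot\nabla Q+Q\Delta\chi-V_K\chi Q+(\chi^5-\chi)Q^5 .
\]
The first two terms differ from $K^{-3}f_P$ by $O(K^{-5})$. The third is
bounded by $CK^{-5}|X|^{-2}$, and $|X|^{-2}\in L^{6/5}(B_1)$. The last term is
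$O(K^{-15})$.
\end{proof}

\begin{lemma}\label{lem:A2}
The solution of \eqref{eq:v} satisfies
\[
\|v\|\le CK^{-8/3},\qquad
\|U^4v\|_*+\Bigl|\int Y_lv\Bigr|\le CK^{-10/3},\qquad
\int U^4v^2\le CK^{-20/3}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:dual}. By \eqref{eq:sob}, it gives
$\|v\|_{L^6(B_1)}\le CK^{-7/3}$. Since $-\Delta v+V_Kv=0$ in $B_{1/2}$,
interior estimates yield $|v|\le CK^{-7/3}$ in $B_{1/4}$. Outside $B_{1/4}$ we
have $U^4+|Y_l|\le CK^{-12}$. The remaining bounds now follow from
Lemma~\ref{lem:A1} and the second inequality in \eqref{eq:dual}.
\end{proof}

\section{Energy Expansion}

Define
\[
I(P)=\int|\nabla\chi|^2P^2,\qquad
T_K(P)=\max_{\varphi\in\cH_K}\Bigl(2\int f_P\varphi-\|\varphi\|^2\Bigr).
\]
The maximum is attained at $\varphi=K^3v$, so that $T_K(P)=K^6\|v\|^2$.

\begin{proposition}\label{prop:B1}
Uniformly on $D_K\times\cA$,
\[
\Psi_K(b,A)=w(b)t^2C_*(\zeta)+\sigma\bigl(I(P)-T_K(P)\bigr)+o(1).
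\]
\end{proposition}

\begin{proof}
The equation for $Q$ gives
$\int|\nabla U|^2=\int\chi^2Q^6+\int|\nabla\chi|^2Q^2$. Since
$\int Q^6=3C_q$, Lemma~\ref{lem:A1} implies
\[
J_\Sigma(U)=C_q+\tfrac12K^{-6}I(P)+\tfrac12\int V_KU^2+O(K^{-8}).
\]
By \eqref{eq:point} and dominated convergence,
\begin{equation}\label{eq:mass}
\int U^2=K^{-4}\bigl(t^2C_*(\zeta)+o(1)\bigr).
\end{equation}
In view of \eqref{eq:VK}, we obtain
$\int V_KU^2=K^{-6}(W(b)t^2C_*(\zeta)+o(1))$.

Next,
\[
\Phi_K-J_\Sigma(U)=-\int E\phi+\frac12\|\phi\|^2-\frac52\int U^4\phi^2
+O\bigl(\|\phi\|_{L^6}^3\bigr).
\]
The remainder is $O(K^{-7})$ by \eqref{eq:sob} and \eqref{eq:phi}. Writing
$\phi=v+(\phi-v)$ and using Lemma~\ref{lem:A2}, \eqref{eq:form}, and
\eqref{eq:phi}, we find $\int U^4\phi^2\le CK^{-20/3}$. By \eqref{eq:far},
replacing $E$ with $K^{-3}f_P$ costs $O(K^{-22/3})$. Finally, \eqref{eq:v}
gives
\[
-K^{-3}\int f_P\phi+\tfrac12\|\phi\|^2
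=\tfrac12\|\phi-v\|^2-\tfrac12\|v\|^2
=-\tfrac12K^{-6}T_K(P)+O(K^{-20/3}).
\]
Adding these contributions proves the proposition.
\end{proof}

For saddle points of $w$ we also need the derivative in $b$. As
in~\cite{PWY}, it is obtained from a local Pohozaev identity.

\begin{proposition}\label{prop:B2}
In case \textup{(b)}, uniformly on the set where $\Psi_K\ge0$,
\[
\nabla_b\Psi_K(b,A)=t^2C_*(\zeta)\nabla w(b)+o(1).
\]
\end{proposition}

\begin{proof}
We work in the original variables and extend all functions to $\Omega$ by
symmetry. Fix a unit vector $e\in\Pi$ and put
\[
k=e_1/\rho,\qquad \cX(x)=e+k(x-b),\qquad
\Lambda=\cX\cdot\nabla+\tfrac k2 .
\]
The field $\cX$ is the sum of $kx$ and a vertical vector, so it commutes with
the symmetries. If $b$ moves in the direction $e$ with $A$ fixed, then
\[
\delta U=-\Lambda U,\qquad
\delta Y_l=-\bigl(\cX\cdot\nabla+\tfrac52k\bigr)Y_l .
\]
An integration by parts in \eqref{eq:dPhi} gives
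$\delta\Phi_K=-\sum_lc_l\int_\Sigma Y_l\Lambda u$, where $u=U+\phi$.

Let $\eta$ be a fixed axially symmetric cutoff function. We choose it with
compact support in the region where $V$ is $C^1$, and equal to $1$ near the
circles through the points of $D$. Then $\eta=1$ on $\supp Y_l$. By elliptic
regularity $u\in W^{2,2}_{\rm loc}\cap C^1$, so \eqref{eq:proj} and another
integration by parts yield
\begin{equation}\label{eq:poh}
\begin{aligned}
\delta\Phi_K&=-\frac1K\int_\Omega(-\Delta u+Vu-u^5)\,\eta\Lambda u\\
&=\int_\Sigma\eta\bigl(kV+\tfrac12\cX\cdot\nabla V\bigr)u^2
+O\Bigl(\int_{\Sigma\cap\supp\nabla\eta}(|\nabla\phi|^2+\phi^2+\phi^6)\Bigr).
\end{aligned}
\end{equation}
At $x=b$, the coefficient $kV+\frac12\cX\cdot\nabla V$ equals
$e\cdot\nabla W(b)/(2\rho^2)$. By \eqref{eq:mass}, in the present variables,
\[
\int_\Sigma U^2=\rho^2K^{-6}\bigl(t^2C_*(\zeta)+o(1)\bigr).
\]
Also $\int_\Sigma\phi^6\le CK^{-14}$. The proposition thus follows from
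\eqref{eq:poh} once we prove that
\begin{equation}\label{eq:small}
\int_{\Sigma\cap\supp\eta}\phi^2
+\int_{\Sigma\cap\supp\nabla\eta}|\nabla\phi|^2=o(K^{-6}).
\end{equation}

We first note that $T_K(P)\le C$. If $\sigma=1$, this follows from
$\Psi_K\ge0$ and Proposition~\ref{prop:B1}. If $\sigma=-1$, functions in
$\cH_K$ vanish on the flat faces, and it follows from Sobolev's inequality.
Hence $\widehat v=K^{5/2}v$ is bounded in $\cH$, while
$K^{5/2}(\phi-v)\to0$ in $\cH$ by \eqref{eq:phi}.

Pass to a subsequence along which $b$ converges and $\widehat v$ converges
weakly. If $\sigma=-1$, the limit is zero by \eqref{eq:ang}. If $\sigma=1$,
the limit solves $(-\Delta+V)\widehat v=0$ outside a circle. A circle has zero
capacity in $\R^3$, so the equation holds in $\Omega$, and the limit is again
zero because $V\ge0$. By Rellich's theorem, $\widehat v\to0$ in
$L^2_{\rm loc}$. Since $(-\Delta+V)\widehat v=0$ near $\supp\nabla\eta$,
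Caccioppoli's inequality gives $\nabla\widehat v\to0$ in
$L^2(\supp\nabla\eta)$. This proves \eqref{eq:small}.
\end{proof}

\section{The Interaction in a Slab}

As $K\to\infty$, the faces of $\Sigma_b$ converge locally to those of the slab
$S=\{|X_2|<\pi\}$. Let $P$ be as in \eqref{eq:Pdef}, now with arbitrary
$a\in\R$ and $p\in\Pi$. For an open set $G\supset B_1$, define
\[
T^-(G,P)=\sup_{\varphi\in C_c^\infty(G)}
\Bigl(2\int f_P\varphi-\int_G|\nabla\varphi|^2\Bigr).
\]
Define $T^+(S,P)$ by the same formula, with $G=S$ and the supremum taken over
$\varphi\in C_c^\infty(\R^3)$. By a \emph{half-slab} we mean a set
$S'=S\cap\{X\cdot\nu<d\}$, where $\nu\in\Pi$ is a unit vector and $d\ge2$.

\begin{lemma}\label{lem:C1}
There are $\kappa\in(0,\infty)$ and $\kappa_0\in(0,\infty]$, with
$\kappa_0=\infty$ exactly when $\sigma=1$, such that
\[
\sigma\bigl(I(P)-T^\sigma(S,P)\bigr)=-\kappa|p|^2-\kappa_0a^2 .
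\]
Moreover, $T^-(S',P)<T^-(S,P)$ for every half-slab $S'$ and every $P\neq0$.
\end{lemma}

\begin{proof}
The function $\varphi_0=(1-\chi)P$ solves $-\Delta\varphi_0=f_P$ in $\R^3$.
Since $P$ is harmonic away from the origin,
\[
\int f_P\varphi_0=\int_{\R^3}|\nabla\varphi_0|^2=I(P),\qquad
\int f_P=4\pi a .
\]
Thus $T^-(\R^3,P)=I(P)$, and $\varphi_0$ is the unique maximizer in
$D^{1,2}(\R^3)$.

Let $\sigma=-1$ and $P\ne0$. The function $\varphi_0$ does not vanish outside
$S$, so $T^-(S,P)<I(P)$. Hence $I-T^-(S,\cdot)$ is a positive definite
quadratic form in $(a,p)$. It is invariant under rotations about the
$X_2$-axis, and therefore has the form $\kappa|p|^2+\kappa_0a^2$.

Let $\varphi$ be the maximizer for $S$. If $T^-(S',P)=T^-(S,P)$, uniqueness
shows that $\varphi=0$ in $S\setminus S'$. But $\chi P+\varphi$ is harmonic in
the connected set $S\setminus\{0\}$. It would then vanish identically, which
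is impossible because it is singular at the origin.

Let $\sigma=1$. The slab is a bounded interval times $\R^2$. Logarithmic
cutoffs therefore give compactly supported functions which equal $1$ on any
given ball and have arbitrarily small Dirichlet integral in $S$. If $a\ne0$,
multiples of these functions show that $T^+(S,P)=\infty$. If $a=0$, then
$\int f_P=0$, and Poincar\'e's inequality gives
\begin{equation}\label{eq:poin}
\Bigl|\int f_P\varphi\Bigr|\le C|p|\,\|\nabla\varphi\|_{L^2(B_1)} .
\end{equation}
In this case $T^+(S,P)$ is a finite quadratic form in $p$, again invariant
under rotations. Testing with cutoffs of $\varphi_0$, we obtain
\[
T^+(S,P)\ge I(P)+\int_{\R^3\setminus S}|\nabla P|^2>I(P)\qquad(p\neq0).
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:C2}
Let $b_K\in D_K$ and $P_K\to P$, and let $d_K=K\dist(b_K,\partial\Omega)$.
\begin{enumerate}
\item If $d_K\to\infty$, then $\liminf T_K(P_K)\ge T^\sigma(S,P)$.
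\item If $\sigma=-1$, then $\limsup T_K(P_K)\le T^-(S,P)$. The inequality is
strict if $P\ne0$ and $d_K$ is bounded.
\item If $\sigma=1$ and $a_K=0$, then $\limsup T_K(P_K)\le T^+(S,P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $f_P$ is even in $X_2$, the suprema defining $T^\pm(S,P)$ may be
taken over even functions. For large $K$, any such test function, restricted
to $\Sigma_{b_K}$, defines an element of $\cH_K$. By \eqref{eq:VK}, its
squared norm tends to its Dirichlet integral over $S$.

(ii) Let $\varphi_K$ be the maximizer for $T_K(P_K)$, extended by zero outside
$\Sigma_{b_K}$. We have $\|\varphi_K\|^2=\int f_{P_K}\varphi_K$, so
$\varphi_K$ is bounded in $D^{1,2}(\R^3)$ by \eqref{eq:coer}. Any weak limit
$\varphi$ vanishes outside $S$, and hence belongs to $D_0^{1,2}(S)$. Along the
corresponding subsequence, \eqref{eq:coer} gives
\begin{equation}\label{eq:lsc}
\limsup T_K(P_K)\le2\int f_P\varphi-\int_S|\nabla\varphi|^2 .
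\end{equation}
This proves the inequality. If $d_K$ is bounded, we are in case (c). Along a
further subsequence, the rescaled balls converge to a half-space, and
$\varphi$ vanishes outside a half-slab $S'$. The right-hand side of
\eqref{eq:lsc} is then at most $T^-(S',P)<T^-(S,P)$.

(iii) By \eqref{eq:poin} and $V\ge0$, the maximizers $\varphi_K$ have bounded
norm. Subtracting their means on $B_1$ does not change
$\int f_{P_K}\varphi_K$. After this subtraction, a subsequence converges
weakly in $H^1_{\rm loc}(S)$ to a function $\varphi$ with
$\nabla\varphi\in L^2(S)$, and \eqref{eq:lsc} holds. Truncating $\varphi$,
multiplying by the logarithmic cutoffs above, and smoothing, we can
approximate $\nabla\varphi$ in $L^2(S)$ by gradients of functions in
$C_c^\infty(\R^3)$. By \eqref{eq:poin}, the right-hand side of \eqref{eq:lsc}
is therefore at most $T^+(S,P)$.
\end{proof}

\end{document}
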